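\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathrsfs,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathscr F}
\newcommand{\A}{\mathscr A}
\newcommand{\LL}{\mathscr L}
\newcommand{\XX}{\mathscr X}
\newcommand{\YY}{\mathscr Y}
\newcommand{\M}{\mathcal M}
\newcommand{\D}{\mathcal D}
\newcommand{\U}{\mathcal U}
\newcommand{\Q}{\mathcal Q}
\newcommand{\V}{\mathcal V}
\newcommand{\bv}{\mathbf v}
\newcommand{\db}{\bar\partial}
\newcommand{\bdd}{\mathrm b}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Center manifolds without smallness]{Center manifolds without smallness for nonlinear elliptic problems on a strip}
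\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a center manifold theorem for fully nonlinear elliptic equations on a planar strip that needs neither smallness of the solutions nor any spectral hypothesis. All solutions obeying a prescribed bound lie on a finite-dimensional, locally invariant $C^1$ manifold, and their boundary traces solve a single autonomous scalar ODE. The restriction to two dimensions is necessary: in every higher dimension we construct a smooth quasilinear equation on a cylinder that admits no such reduction.

As an application, we show that the profiles of steady water waves of any amplitude, with any smooth vorticity or stratification, are governed by an ODE of finite order. The class of waves treated includes all those that stay away from horizontal stagnation, and many with critical layers. A Lipschitz version of the reduction covers internal waves and bores in a two-layer fluid.
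\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper is about the set of all bounded solutions, large as well as small, of a nonlinear elliptic PDE on the strip $\Omega=\R\times(0,1)$. With coordinates $(x,y)$ and walls $\Gamma_j=\R\times\{j\}$, the problem is
\begin{equation}\label{pde}
\left\{\begin{aligned}
\mathcal F(y,u,\nabla u,D^2u)&=0&&\text{in }\Omega,\\
\mathcal G_j(u,\nabla u)&=0&&\text{on }\Gamma_j,\quad j=0,1.
\end{aligned}\right.
\end{equation}
Here $\mathcal F=\mathcal F(y,z,p,r)$ is $C^\infty$ on a relatively open set $\mathcal O\subset[0,1]\times\R\times\R^2\times\R^{2\times2}_{\rm sym}$ whose slices $\mathcal O_y$ are convex. We assume ellipticity, meaning that $\mathcal F_r$ is positive definite on $\mathcal O$. Each wall carries either the Dirichlet condition $\mathcal G_j=z$ or a $C^\infty$ oblique condition, normalized so that $\partial\mathcal G_j/\partial p_2>0$ on $\mathcal O_j$. Steady water waves and anti-plane shear deformations of an elastic slab are both described by problems of this form.

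For small solutions the picture is classical. Following Kirchg\"assner \cite{Kirch}, one thinks of $x$ as time. Center manifold theorems such as those of Mielke \cite{M88}, Amick and Turner \cite{AT}, and Faye and Scheel \cite{FS} then place the solutions near an $x$-independent state on a finite-dimensional manifold. Chen, Walsh, and Wheeler \cite{CWW} gave this a very concrete form for quasilinear equations. If the principal transversal eigenvalue is zero, then the trace of every small solution on a fixed horizontal line solves one second-order ODE and determines the solution. Large solutions are usually reached by other means. Global bifurcation produces curves of periodic waves \cite{CSV} and of monotone fronts \cite{CWW2,CWW3}, but it follows solutions of a prescribed type and does not describe the others.

It is natural to ask whether the reduction itself survives at large amplitude. Mielke \cite{M94} and Babin \cite{Babin} showed that it does for certain semilinear problems, where gaps in the transversal spectrum dominate the nonlinearity. Without such gaps the bounded solutions still form a compact dynamical system \cite{FSV}, but Mielke and Zelik \cite{MZ} found abstract elliptic equations for which it has infinite dimension and infinite entropy. For \eqref{pde} no gap condition can be expected. The exponents $k\pi$ of the Laplacian on $\Omega$ are equally spaced. A zeroth-order term moves the $k$-th of them by $O(1/k)$, but a first-order term moves it by $O(1)$, and a change in the principal part moves it by $O(k)$. Along a large solution these changes depend on $x$. To our knowledge, it was not known even whether the bounded solutions of a general quasilinear equation on a strip form a set of finite dimension.

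We show that the reduction holds at every amplitude for every problem \eqref{pde}, and that it fails on cylinders of dimension three and higher.

The positive result rests on two ideas. The first is to measure growth in a variable adapted to the solution. In isothermal coordinates, and after a complex change of gauge, the linearization at any bounded solution becomes the Cauchy--Riemann operator up to terms that are negligible at high frequency. This restores the gaps, though their location now varies from one solution to the next. The same two transformations are used in the spectral theory of periodic operators in the plane \cite{BS,SS}. A gauge transformation also underlies the inertial manifolds of Kostianko and Zelik \cite{KZ} for parabolic systems on an interval. For $\Delta+V$, the bound on decay rates that comes from gaps is known; see \cite{Elton}.

The second idea turns these moving gaps into a manifold, although the equation defines no flow. As in the finite-dimensional theory of Chow, Liu, and Yi \cite{CLY} and Bonatti and Crovisier \cite{BC}, Whitney's extension theorem provides a first approximation. In place of their graph transform, we solve a fixed point problem for a compactly supported source term. As in \cite{FS,CWW}, the PDE is never rewritten as an evolution equation.

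\subsection*{Notation}
We write $T_tu=u(\cdot+t,\cdot)$ for translation and $\Omega_x=(x-1,x+1)\times(0,1)$. A subscript $\bdd$ on a H\"older space means that the norm is finite on the whole strip. Let $\V u:=u(\cdot,1)$ if the condition on $\Gamma_1$ is oblique, and $\V u:=u_y(\cdot,1)$ if it is Dirichlet. Given $N$ and a function $v(x)$, we put $\bv:=(v,v',\dots,v^{(N-1)})$, and
\[
Pu:=\bv(0)\in\R^N\qquad\text{where } v=\V u .
\]
The positive constants $c$ and $C$ may change from line to line.

\subsection{Statement of results}
Fix $\alpha\in(0,1)$, a number $R$, and a compact set $\mathcal K\subset\mathcal O$, both as large as we please. Let $\A$ be the set of solutions of \eqref{pde} such that
\begin{equation}\label{bound}
\|u\|_{C^{2+\alpha}_\bdd(\overline\Omega)}\le R,\qquad (y,u,\nabla u,D^2u)\in\mathcal K\quad\text{on }\overline\Omega .
\end{equation}
No periodicity, symmetry, or behavior at infinity is imposed.

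\begin{theorem}[Global center manifold reduction]\label{main}
There exist an integer $N$, a $C^1$ submanifold $\M\subset\R^N$, a function $f\in C^1(\R^N)$, and a $C^1$ map $\Psi\colon\M\to C^{2+\alpha}(\overline{\Omega_0})$ with $P\Psi=\operatorname{id}$, such that $\M$ is locally invariant for the ODE
\begin{equation}\label{ode}
v^{(N)}=f(v,v',\dots,v^{(N-1)})
\end{equation}
and the following hold.
\begin{enumerate}[label=\rm(\alph*)]
\item If $u\in\A$, then $v=\V u$ solves \eqref{ode}. Moreover, for all $x\in\R$ we have $\bv(x)\in\M$ and
\[
u(x+t,y)=\Psi(\bv(x))(t,y)\qquad\text{for }|t|\le1 .
\]
\item Conversely, let $v$ solve \eqref{ode} on an open interval $I$, with $\bv(I)\subset\M$. Then $u(x,y):=\Psi(\bv(x))(0,y)$ solves \eqref{pde} for $x\in I$, and $\V u=v$. If $I=\R$, then $u\in C_\bdd^{2+\alpha}(\overline\Omega)$.
\end{enumerate}
\end{theorem}

The reduction also commutes with linearization.

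\begin{theorem}[Linearization]\label{linearization}
Let $u\in\A$ and $v=\V u$. The map $\dot u\mapsto\dot v=\V\dot u$ is a bijection from the $C_\bdd^{2+\alpha}$ solutions of the linearization of \eqref{pde} at $u$ onto the solutions of $\dot v^{(N)}=Df(\bv)\dot\bv$ for which $\dot\bv$ is bounded and tangent to $\M$.
\end{theorem}

In particular, the behavior found in \cite{MZ} never occurs for \eqref{pde}.

\begin{corollary}[Finite dimension]\label{dimension}
With the metric of $C^2(\overline{\Omega_0})$, the set $\A$ has finite box dimension, and translation on $\A$ has finite topological entropy. For all $u,u'\in\A$,
\[
\|u-u'\|_{C^2(\overline{\Omega_x})}\ge ce^{-C|x|}\|u-u'\|_{C^2(\overline{\Omega_0})} .
\]
\end{corollary}

The local theorem of \cite{CWW} holds on cylinders of any dimension. The global one does not.

\begin{theorem}[Failure in higher dimensions]\label{failure}
For each $n\ge3$ there are a smooth bounded domain $\Omega'\subset\R^{n-1}$ and a smooth, $x$-independent, uniformly elliptic quasilinear equation on $\R\times\Omega'$, with Neumann boundary conditions, that has two solutions $u_0\ne u_1$, bounded with all their derivatives, such that
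\[
|\partial^\beta(u_1-u_0)|\le C_\beta\exp(-ce^{c|x|})\qquad\text{for every multi-index }\beta .
\]
\end{theorem}

By Gr\"onwall's inequality, distinct bounded orbits of a locally Lipschitz ODE approach each other at most exponentially. So for this equation no finite list of Lipschitz local observables can both determine the solution and satisfy such an ODE.

Our main application is to hydrodynamics, and its statement is deferred to Section~\ref{sec ww}. There the function $v$ is the height of the free surface, so \eqref{ode} is an exact equation for the wave profile.

\begin{remark}
We do not estimate $N$, and we claim no more than $C^1$ regularity for $\M$. For problems with an internal interface we obtain a Lipschitz ODE but no invariant manifold. Theorem~\ref{failure} leaves open whether the solution set can have infinite dimension when $n\ge3$.
\end{remark}

\subsection{Plan of the article}
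Theorems~\ref{main} and~\ref{linearization} are proved in Section~\ref{sec general}. The linear theory occupies Section~\ref{sec linear}, the manifold is built in Sections~\ref{sec approx}--\ref{sec proof}, and Section~\ref{sec ext} adds parameters and interfaces. Section~\ref{sec failure} contains the proof of Theorem~\ref{failure}, and Section~\ref{sec ww} treats water waves.

\section{Center manifolds for nonlinear elliptic PDE on a strip}\label{sec general}

By Schauder theory, $\A$ is bounded in every $C^m_\bdd(\overline\Omega)$. It is therefore compact in $C^\infty_{\rm loc}(\overline\Omega)$, and we are free to work in Sobolev spaces. For an integer $k\ge4$ to be fixed later, set
\[
\XX:=\{w\in H^k(\Omega): w=0\text{ on the Dirichlet walls}\},\qquad
\YY:=H^{k-2}(\Omega)\times\prod_{\Gamma_j\text{ oblique}}H^{k-3/2}(\Gamma_j).
\]
The Dirichlet conditions are always understood to hold. We write $\|\cdot\|_x$ for either norm computed on $\Omega_x$. Let $\XX_0$ be the space of restrictions of elements of $\XX$ to $\Omega_0$, and let $\YY_c\subset\YY$ consist of the elements supported in $\overline{\Omega_0}$. We abbreviate \eqref{pde} as $\F(u)=0$. The operator $\F$ is local, and it is smooth near $\A$ in $\XX_0$.

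Fix $\kappa\in C_c^\infty(-1,1)$ with $\kappa\ge0$ and $\int\kappa=1$, and let $\theta(x):=\int_{-\infty}^x\kappa$. For $\ell\ge3$, let $\zeta_\ell(x)$ equal $1$ for $|x|\le\ell$ and $0$ for $|x|\ge\ell+1$, with derivatives bounded independently of $\ell$.

\subsection{Linear theory}\label{sec linear}
Consider linear problems $L=(\mathcal L,B_j)$ with real coefficients, where
\[
\mathcal L=a^{il}\partial_i\partial_l+a^i\partial_i+a^0\quad\text{in }\Omega,\qquad B_j=\beta_j\cdot\nabla+c_j\quad\text{on each oblique wall}.
\]
Let $\LL$ be the class of those for which the matrix $a=(a^{il})$ and the components $\beta_{j2}$ have a fixed positive lower bound, and the $C^m_\bdd$ norms of the coefficients are at most fixed constants $C_m$. This class is convex, translation invariant, and compact in the $C^\infty_{\rm loc}$ topology. Since the slices of $\mathcal O$ are convex, we can choose the constants so that
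\begin{equation}\label{difference operator}
L_{u,u'}:=\int_0^1\F_u(u+t(u'-u))\,dt\in\LL\qquad\text{for all }u,u'\in\A .
\end{equation}
All estimates in this subsection are uniform over $\LL$.

\subsubsection*{Reduction to the Cauchy--Riemann operator}

\begin{lemma}[Coordinates and gauge]\label{gauge}
For each $L\in\LL$ there are a diffeomorphism $Z=X+iY$ of $\overline\Omega$ preserving both walls, and smooth complex functions $b$ and $s=\sigma+i\omega$, with the following properties. Here $\partial,\db$ are the complex derivatives with respect to $Z$.
\begin{enumerate}[label=\rm(\roman*)]
\item $DZ$, $DZ^{-1}$, $b$, $\omega$, and $\nabla\sigma$ are bounded with all their derivatives, and $X_x(x,0)\ge c$.
\item For real $w$, the function $W:=\partial w+\bar bw$ satisfies
\begin{equation}\label{CR}
\db(e^sW)=e^s(q\mathcal Lw+q'w)\quad\text{in }\Omega,\qquad
\im(e^sW)=e^\sigma(q_jB_jw+q_j'w)\quad\text{on }\Gamma_j,
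\end{equation}
with smooth bounded coefficients. On a Dirichlet wall, $\im(e^sW)=0$.
\item $X$ and $\sigma$ vanish at the origin and depend continuously on $L$, locally uniformly. Translating $L$ by $t$ replaces them by $T_tX-X(t,0)$ and $T_t\sigma-\sigma(t,0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the measurable Riemann mapping theorem \cite{AIM}, there is a quasiconformal map $Z$ of $\Omega$ onto itself that fixes the two ends and the origin and is conformal for the metric $a^{-1}$. As $a$ is smooth, $Z$ is smooth up to the walls and has nonzero Jacobian. With $\hat a:=a/\sqrt{\det a}$, the function $Y$ is the unique bounded solution of
\[
\nabla\cdot(\hat a\nabla Y)=0,\qquad Y=j\text{ on }\Gamma_j,
\]
and $\nabla X$ is the rotation of $\hat a\nabla Y$ by $-\pi/2$. Schauder estimates bound the derivatives of $Y$, and uniqueness shows that $Y$ depends continuously on $L$ in $C^\infty_{\rm loc}$. Since $\LL$ is compact and translation invariant, the positive function $|\nabla Y|$ has a uniform positive lower bound. The claims about $Z$ follow.

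In the new coordinates, and up to positive factors bounded above and below, the operators are
\begin{equation}\label{normal form}
\db\partial+b\partial+\bar b\db+\tilde c,\qquad \partial_Y+\tilde\beta_j\partial_X+\tilde c_j .
\end{equation}
This defines $b$. Let $\omega$ be the bounded solution of $\Delta\omega=4\im\partial b$ with $\omega=-\arctan\tilde\beta_j$ on oblique walls and $\omega=\pi/2$ on Dirichlet walls. Then the equations
\[
\sigma_X=\omega_Y+2\re b,\qquad\sigma_Y=-\omega_X+2\im b
\]
are compatible, and they say that $\db s=b$. Thus $\db(e^sW)=e^s(\db+b)(\partial+\bar b)w$, and the product $(\db+b)(\partial+\bar b)$ differs from the first operator in \eqref{normal form} only at order zero. On an oblique wall,
\[
\im(e^{i\omega}\partial w)=-\frac{w_Y+\tilde\beta_jw_X}{2(1+\tilde\beta_j^2)^{1/2}},
\]
while on a Dirichlet wall $\im(i\partial w)=w_X/2=0$. This proves (ii). The remaining claims follow from Schauder estimates and the uniqueness of $\omega$.
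\end{proof}

\begin{proposition}[Invertibility]\label{invertible}
There is $\tau\in\pi(\mathbb N+\frac12)$, independent of $L$ and $k$, such that the weights
\[
\phi_\pm(x)=\phi_\pm^L(x):=\pm\tau X(x,0)-\sigma(x,0)
\]
satisfy $\pm\phi_\pm'\ge1$, and $e^{-\phi_\pm}Le^{\phi_\pm}\colon\XX\to\YY$ has a uniformly bounded inverse.
\end{proposition}

\begin{proof}
We work in the coordinate $Z$ and use the weight $\phi:=\pm\tau X-\sigma$. It differs from $\phi_\pm$ by a function that is bounded with all its derivatives, so it defines the same spaces.

We first claim that for $\Phi\in C_c^\infty(\overline\Omega;\mathbb C)$ and $\varsigma\in\pi(\mathbb Z+\frac12)$,
\begin{equation}\label{model}
\|e^{-\varsigma X}\Phi\|_{L^2(\Omega)}\le C\|e^{-\varsigma X}\db\Phi\|_{L^2(\Omega)}+C\|e^{-\varsigma X}\im\Phi\|_{L^2(\partial\Omega)},
\end{equation}
with $C$ absolute. The functions $e^{im\pi Y}$, $m\in\mathbb Z$, are an orthonormal basis of $L^2((0,1);\mathbb C)$ regarded as a real Hilbert space. Integrating by parts, the coefficients $\Phi_m=\re\int_0^1\Phi e^{-im\pi Y}dY$ satisfy
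\[
\Phi_m'-m\pi\Phi_m=2(\db\Phi)_m+(-1)^m\im\Phi(X,1)-\im\Phi(X,0).
\]
By the Fourier transform, the weighted $L^2(\R)$ norm of $\Phi_m$ is at most $|m\pi-\varsigma|^{-1}$ times that of the right-hand side. Squaring and summing gives \eqref{model}.

Let $\|\cdot\|_\phi$ and $|\cdot|_\phi$ be the $L^2$ norms on $\Omega$ and $\partial\Omega$ with weight $e^{-\phi}$. For smooth compactly supported $w$, apply \eqref{model} to $\Phi=e^sW$. By \eqref{CR},
\begin{equation}\label{carleman}
\|\nabla w\|_\phi\le C\big(\|\mathcal Lw\|_\phi+|Bw|_\phi+\|w\|_\phi+|w|_\phi\big),
\end{equation}
with $C$ independent of $\tau$. For large $\tau$ we have $\pm\phi_X\ge\tau/2$, so the identity $\int e^{-2\phi}ww_X=\int\phi_Xe^{-2\phi}w^2$ gives $\|w\|_\phi\le2\tau^{-1}\|w_X\|_\phi$. Since $\phi_Y$ is bounded independently of $\tau$, we also have
\[
|w|_\phi^2\le C\|w\|_\phi(\|w\|_\phi+\|w_Y\|_\phi)\le C\tau^{-1}\|\nabla w\|_\phi^2 .
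\]
For $\tau$ large the last two terms in \eqref{carleman} can therefore be absorbed. With $\tau$ now fixed, summing the local elliptic estimates along the strip yields
\begin{equation}\label{a priori}
\|e^{-\phi}w\|_\XX\le C\|e^{-\phi}Lw\|_\YY .
\end{equation}

For surjectivity, multiply $b,\tilde c,\tilde\beta_j,\tilde c_j$ in \eqref{normal form} by $t\in[0,1]$, and form the corresponding gauge and weight $\phi^t$. We may take $\tau$ so large that \eqref{a priori} holds uniformly in $t$. The gradient of $\phi^t$ is continuous in $t$ in every $C^m_\bdd$, so the conjugated operators are norm continuous in $t$. At $t=0$ we have the Laplacian with Neumann or Dirichlet conditions, and $\phi^0=\varsigma X$. If the walls are of the same type, then $\varsigma\in\pi(\mathbb Z+\frac12)$. Otherwise $\sigma=\pm\pi X/2$ and $\varsigma\in\pi\mathbb Z$. In neither case is $\varsigma^2$ an eigenvalue of $-\partial_Y^2$, so separation of variables gives invertibility at $t=0$. The method of continuity completes the proof.
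\end{proof}

By Lemma~\ref{gauge}(iii), the weights are continuous in $L$ and satisfy
\begin{equation}\label{cocycle}
\phi_\pm^{T_tL}(x)=\phi_\pm^L(x+t)-\phi_\pm^L(t).
\end{equation}

\subsubsection*{Green's operators and the center space}

\begin{lemma}[Green's operators]\label{green}
There is $\mu>0$ with the following property. For $g\in\YY_c$, the problem $Lw=g$ has exactly one solution $w=G^\pm_Lg$ with $\|w\|_x=O(e^{\phi_\pm(x)})$, and
\begin{equation}\label{green bound}
\|G_L^\pm g\|_x\le Ce^{\phi_\pm(x)-\mu|x|}\|g\|_\YY .
\end{equation}
As operators into $H^k$ of any bounded piece of $\Omega$, the $G_L^\pm$ are norm continuous in $L$.
\end{lemma}

\begin{proof}
Adding or subtracting $\mu(1+x^2)^{1/2}$ from the weight changes the conjugated operator by $O(\mu)$ in norm, so it remains invertible for small $\mu$. The smaller weight gives existence and \eqref{green bound}, and the larger gives uniqueness. For continuity, note that
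\[
L(\zeta_\ell G^\pm_{L'}g-G_L^\pm g)=[L',\zeta_\ell]G^\pm_{L'}g+(L-L')\zeta_\ell G^\pm_{L'}g .
\]
The right-hand side is supported in $|x|\le\ell+1$. As $L'\to L$, its norm with weight $e^{-\phi_\pm^L}$ is at most $(Ce^{-\mu\ell}+o(1))\|g\|_\YY$. Apply Proposition~\ref{invertible} and let $\ell\to\infty$.
\end{proof}

Put $\overline\phi:=\max(\phi_+,\phi_-)$. This equals $\phi_+$ for $x\ge0$ and $\phi_-$ for $x\le0$, and $0\le\overline\phi\le C|x|$. The \emph{center space} of $L$ is
\[
E_L:=\big\{w: Lw=0,\ \|w\|_x=O(e^{\overline\phi(x)})\big\}.
\]
It contains every bounded solution, and $E_{T_tL}=T_tE_L$ by \eqref{cocycle}.

\begin{lemma}[Center space]\label{center}
Every $w\in E_L$ satisfies
\begin{equation}\label{growth}
\|w\|_x\le Ce^{\overline\phi(x)}\|w\|_0 ,
\end{equation}
so we may identify $E_L$ with a subspace of $\XX_0$. It is the range of a projection $\Q_L$ on $\XX_0$ that is norm continuous in $L$. Its dimension $d$ is finite and independent of $L$.
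\end{lemma}

\begin{proof}
The commutator $[L,\theta]\colon\XX_0\to\YY_c$ has lower order than $L$ and is therefore compact. Set $\Q_L:=(G_L^+-G_L^-)[L,\theta]$, which takes values in $E_L$. If $w\in E_L$, then the uniqueness in Lemma~\ref{green} gives
\[
\theta w=G_L^+[L,\theta]w,\qquad(1-\theta)w=-G_L^-[L,\theta]w .
\]
Hence $w=\Q_Lw$, and \eqref{growth} follows. A compact projection has finite rank, and the rank is constant because $\LL$ is connected.
\end{proof}

By \eqref{growth} and elliptic regularity, $E_L$ does not depend on $k$, and the norms $\|\cdot\|_0$ for different $k$ are uniformly equivalent on it.

\begin{lemma}[Finitely many derivatives suffice]\label{jets}
There is $N$ such that $\|w\|_0\le C|Pw|$ for all $L\in\LL$ and $w\in E_L$.
\end{lemma}

\begin{proof}
Otherwise, for every $N$ there are $L_N\in\LL$ and $w_N\in E_{L_N}$ with $\|w_N\|_0=1$ and $|Pw_N|\le1/N$. By \eqref{growth}, a subsequence converges in $C^\infty_{\rm loc}$ to a solution $w\ne0$ of some $L\in\LL$, and $\V w$ vanishes to infinite order at $x=0$. The boundary condition and the equation then force all derivatives of $w$ to vanish at $(0,1)$.

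Extend $q_1'$ in \eqref{CR} smoothly to $\overline\Omega$, taking $q_1'=0$ in the Dirichlet case. The vector $\mathbf w:=(w,\,e^sW-ie^\sigma q_1'w)$ is real on $\Gamma_1$ and satisfies $|\db\mathbf w|\le C|\mathbf w|$ on bounded sets. Its Schwarz reflection across $\Gamma_1$ is locally Lipschitz and satisfies the same inequality. By Carleman's theorem, such a function vanishes identically once it vanishes to infinite order at a point; see \cite[Section 2]{FHS}. This is a contradiction.
\end{proof}

We now fix this $N$ and take $k:=N+4$, so that $P$ and $P\partial_x$ are bounded on $\XX_0$.

\subsection{An approximate manifold}\label{sec approx}
For $u\in\A$, objects attached to $L_u:=\F_u(u)$ will carry the index $u$. If $u,u'\in\A$, then $u'-u$ is a bounded solution for the operator \eqref{difference operator}. Lemmas~\ref{center} and~\ref{jets} therefore give
\begin{equation}\label{lipschitz}
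\|u'-u\|_x\le Ce^{C|x|}|Pu'-Pu| .
\end{equation}
In particular, $P$ is a homeomorphism of $\A$ onto a compact subset of $\R^N$. Moreover,
\begin{equation}\label{chords}
(1-\Q_u)(u'-u)=(\Q_{L_{u,u'}}-\Q_u)(u'-u)=o(|Pu'-Pu|)\quad\text{in }\XX_0,
\end{equation}
uniformly as $|Pu'-Pu|\to0$.

\begin{lemma}[Approximate manifold]\label{approx}
There exist a smooth Riemannian manifold $\Sigma$ of dimension $d$, a homeomorphism $u\mapsto\xi_u$ of $\A$ onto a compact set $K\subset\Sigma$, a $C^1$ vector field $f_0$ on $\Sigma$ with local flow $\Theta^0$, and a $C^1$ map $\Psi_0\colon\Sigma\to\XX_0$ with the following properties. For $u\in\A$ and $t\in\R$, the derivative $D\Psi_0(\xi_u)$ is an isomorphism onto $E_u$, and
\begin{equation}\label{conjugacy}
\Psi_0(\xi_u)=u,\qquad\Theta_t^0\xi_u=\xi_{T_tu},\qquad D\Psi_0(\xi_{T_tu})D\Theta_t^0(\xi_u)=T_tD\Psi_0(\xi_u).
\end{equation}
\end{lemma}

\begin{proof}
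We use Whitney's extension theorem in the following form \cite[3.1.14]{Federer}. Let $h$ be a Banach-valued map on a compact subset of $\R^N$, and let $h'$ be a continuous field of linear maps on that set. If $h(\bv')-h(\bv)-h'(\bv)(\bv'-\bv)=o(|\bv'-\bv|)$ uniformly, then $h$ has a $C^1$ extension to $\R^N$ whose derivative on the set is $h'$.

Let $\Pi_u$ be the orthogonal projection of $\R^N$ onto $PE_u$. By \eqref{chords} and Lemma~\ref{jets}, Whitney's theorem yields $C^1$ maps $h\colon\R^N\to\R^N$ and $\tilde\Psi\colon\R^N\to\XX_0$ with
\[
h(Pu)=0,\quad Dh(Pu)=1-\Pi_u,\qquad\tilde\Psi(Pu)=u,\quad D\tilde\Psi(Pu)=(P|_{E_u})^{-1}\Pi_u .
\]
Near $P\A$, choose a smooth field $\Pi^\perp$ of orthogonal projections of rank $N-d$ such that $\|\Pi^\perp(Pu)-(1-\Pi_u)\|<1$. Then $\Pi^\perp h$ is a $C^1$ section of a smooth vector bundle. At $Pu$ it vanishes, and its derivative is onto with kernel $PE_u$. Near $P\A$, its zero set $S$ is thus a $C^1$ submanifold with tangent space $PE_u$ at $Pu$.

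There is a $C^1$ diffeomorphism of $S$ onto a smooth submanifold $\Sigma$ of some Euclidean space \cite[Chapter 2]{Hirsch}. Extend it to a neighborhood of $P\A$ in $\R^N$, mollify, and project back to $\Sigma$. After shrinking $S$ and $\Sigma$, we obtain a \emph{smooth} map $\varpi$ whose restriction to $S$ is a $C^1$ diffeomorphism onto $\Sigma$. With $\mathbf f:=P\partial_x\tilde\Psi$, define
\[
\xi_u:=\varpi(Pu),\qquad\Psi_0\circ\varpi:=\tilde\Psi\quad\text{and}\quad f_0\circ\varpi:=D\varpi\,\mathbf f\quad\text{on }S .
\]
For $u\in\A$ and $e\in E_u$, the curve $PT_tu$ is an orbit of $\mathbf f$ lying in $S$. The vector $PT_te$ is tangent to $S$ and solves the variational equation along this orbit. It follows that $\xi_{T_tu}$ is an orbit of $f_0$. Differentiating $f_0\circ\varpi=D\varpi\,\mathbf f$ along $S$ shows that $D\varpi(PT_tu)PT_te$ solves the variational equation of $f_0$. This is \eqref{conjugacy}.
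\end{proof}

\subsection{Reformulation as a fixed point}
Away from $K$, the function $\Psi_0(\xi)$ need not solve the PDE. To correct it, we split the response to a source into a jump in the center space and a rapidly decaying remainder. Set
\[
J_u:=G_u^+-G_u^-\colon\YY_c\to E_u,\qquad H_u:=(1-\theta)G_u^++\theta G_u^- .
\]
Then $\theta J_u+H_u=G_u^+$. Since $L_uH_ug$ is supported in $\overline{\Omega_0}$, it follows that
\begin{equation}\label{parametrix}
L_u(\theta J_u+\zeta_\ell H_u)g=g+[L_u,\zeta_\ell]H_ug .
\end{equation}
From \eqref{cocycle} and \eqref{green bound},
\begin{equation}\label{decay}
\|H_{T_tu}g\|_{-t}\le Ce^{-\overline\phi_u(t)-\mu|t|}\|g\|_\YY\qquad\text{for }|t|\ge2 .
\end{equation}
On the other hand, \eqref{growth} and \eqref{conjugacy} give
\begin{equation}\label{rate}
m_u(t):=\max\{1,\|D\Theta_t^0(\xi_u)\|\}\le Ce^{\overline\phi_u(t)} .
\end{equation}
So along each individual solution, the influence of a distant source decays faster than neighboring orbits separate. This takes the place of a spectral gap.

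Fix $\ell\ge3$ and let $I_\ell:=[-\ell-2,\ell+2]$. By a partition of unity we can choose operators $J(\xi)\colon\YY_c\to T_\xi\Sigma$ and $H(\xi)\colon\YY_c\to\XX$, smooth in $\xi$, such that $H(\xi)g$ is supported in $|x|\le\ell+1$ and
\begin{equation}\label{tolerance}
\sup_{u\in\A}\big(\|D\Psi_0(\xi_u)J(\xi_u)-J_u\|+\|H(\xi_u)-\zeta_\ell H_u\|\big)
\end{equation}
is as small as we like. Given $\xi\in\Sigma$ and a path of sources $\gamma\in C(I_\ell,\YY_c)$, let $\xi(t)$ solve
\[
\xi'(t)=f_0(\xi(t))+J(\xi(t))\gamma(t),\qquad\xi(0)=\xi .
\]
Define a trial solution and its defect by
\begin{align}
\U(\xi,\gamma)&:=\int_{I_\ell}T_{-t}\big[\kappa\Psi_0(\xi(t))+H(\xi(t))\gamma(t)\big]\,dt\,\Big|_{\Omega_0}\in\XX_0,\label{trial}\\
\D(\xi,\gamma)&:=\kappa\Big(\int_{I_\ell}T_{-t}\gamma(t)\,dt-\F(\U(\xi,\gamma))\Big)\in\YY_c .\label{defect}
\end{align}
Both are $C^1$ maps on a neighborhood of $K\times\{0\}$.

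\begin{lemma}[Defect]\label{defect lemma}
For suitable $\ell$, $J$, and $H$, and for all $u\in\A$,
\[
\D(\xi_u,0)=0,\qquad\D_\xi(\xi_u,0)=0,\qquad\|\D_\gamma(\xi_u,0)\gamma\|\le\frac1{20}\sup_{t\in I_\ell}\frac{\|\gamma(t)\|}{m_u(t)} .
\]
\end{lemma}

\begin{proof}
Since $\int\kappa=1$, the identities \eqref{conjugacy} give
\begin{equation}\label{on K}
\U(\xi_u,0)=u,\qquad\U_\xi(\xi_u,0)=D\Psi_0(\xi_u).
\end{equation}
The first two claims follow, because $\F(u)=0$ and $L_u$ annihilates $E_u$.

The derivative $\D_\gamma(\xi_u,0)$ involves only the values of $J$ and $H$ on $K$, and for fixed $\ell$ it depends continuously on them. It is therefore enough to prove the last claim with constant $1/40$ for the exact values, that is, with \eqref{tolerance} equal to zero.

Put $e(t):=T_{-t}J_{T_tu}\gamma(t)\in E_u$. By variation of constants and \eqref{conjugacy}, the variation of $T_{-t}\Psi_0(\xi(t))$ is $\int_0^te(t')\,dt'$. Fubini's theorem gives, for $|x|<1$,
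\[
\int_{I_\ell}\kappa(x-t)\int_0^te(t')\,dt'\,dt=\int_{I_\ell}\big(\theta(x-t)-\mathbf 1_{t<0}\big)e(t)\,dt .
\]
Hence, modulo $E_u$,
\[
\U_\gamma(\xi_u,0)\gamma=\int_{I_\ell}T_{-t}\big[(\theta J_{T_tu}+\zeta_\ell H_{T_tu})\gamma(t)\big]\,dt .
\]
Applying $L_u$ and using \eqref{parametrix}, we find
\[
\D_\gamma(\xi_u,0)\gamma=-\kappa\int_{I_\ell}T_{-t}\big([L_{T_tu},\zeta_\ell]H_{T_tu}\gamma(t)\big)\,dt .
\]
Only $\ell-1\le|t|\le\ell+2$ contributes. By \eqref{decay} and \eqref{rate}, the norm is at most $Ce^{-\mu\ell}\sup_t\|\gamma(t)\|/m_u(t)$, with $C$ independent of $\ell$. Take $\ell$ large.
\end{proof}

We keep these choices from now on, and let the source depend on the point of $\Sigma$. For a Lipschitz map $g\colon\Sigma\to\YY_c$, let $\Theta^g$ be the local flow of $f_0+Jg$, and put
\[
\gamma_g(\xi)(t):=g(\Theta_t^g\xi).
\]
With $\gamma=\gamma_g(\xi)$, the path in \eqref{trial} is $\xi(t)=\Theta_t^g\xi$. We will see in Section~\ref{sec proof} that $\U(\xi,\gamma_g(\xi))$ solves the PDE exactly when $\xi$ is close to $K$, provided that
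\begin{equation}\label{fixed point}
g(\xi)=\D(\xi,\gamma_g(\xi))\qquad\text{for all $\xi$ near $K$.}
\end{equation}

\subsection{Truncation and fixed point mapping}
Let $K_\delta$ be the $\delta$-neighborhood of $K$ in $\Sigma$. Choose $\chi\in C_c^\infty(K_\delta;[0,1])$ with $\chi=1$ on $K_{\delta/2}$ and $|d\chi|\le4/\delta$.

\begin{lemma}[Existence of a fixed point]\label{fixed point lemma}
For small $\delta$ there is $g\in C^1(\Sigma,\YY_c)$ that satisfies \eqref{fixed point} on $K_{\delta/2}$, with $g=0$ and $Dg=0$ on $K$.
\end{lemma}

\begin{proof}
For $\varepsilon\in(0,1]$, let $\mathfrak B$ be the set of $C^1$ maps $g$ that vanish outside $K_\delta$, satisfy $\|Dg\|\le\varepsilon$, and have $g=0$ and $Dg=0$ on $K$. Elements of the uniform closure $\overline{\mathfrak B}$ are $\varepsilon$-Lipschitz and bounded by $\varepsilon\delta$. Define
\[
(\mathcal Tg)(\xi):=\chi(\xi)\D(\xi,\gamma_g(\xi)).
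\]
In this proof $C$ is independent of $\varepsilon$ and $\delta$, and $o(1)$ tends to zero with $\delta$, uniformly in the other variables. We first fix $\varepsilon$ so that $C\varepsilon\le1/2$ for the constants below, and then take $\delta$ small.

To control derivatives, let $\mathfrak A$ be the set of continuous fields of linear maps $A(\xi)\colon T_\xi\Sigma\to\YY_c$ that vanish outside $K_\delta$ and have $\|A\|\le\varepsilon$. For $g\in\overline{\mathfrak B}$ and $A\in\mathfrak A$, let $\Xi^A_t$ solve the variational equation along $\Theta_t^g\xi$ with $A$ in place of $Dg$. In charts,
\[
\partial_t\Xi^A_t=\big(Df_0+(DJ)g+JA\big)\Xi^A_t,\qquad\Xi_0^A=\operatorname{id}.
\]
Set
\[
\mathcal S(g,A)(\xi):=\D\,d\chi+\chi\D_\xi+\chi\D_\gamma\big[t\mapsto A(\Theta_t^g\xi)\Xi_t^A\big],
\]
where $\D$ and its derivatives are evaluated at $(\xi,\gamma_g(\xi))$. For $g\in\mathfrak B$, the chain rule gives $D(\mathcal Tg)=\mathcal S(g,Dg)$.

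Given $\xi\in K_\delta$, pick $u\in\A$ with $\operatorname{dist}(\xi,\xi_u)<\delta$. For $t\in I_\ell$, Gr\"onwall's inequality gives $\operatorname{dist}(\Theta^g_t\xi,\Theta_t^0\xi_u)\le C\delta$, as well as
\[
\|\Xi_t^A\|\le m_u(t)+C\varepsilon+o(1)\le2m_u(t),\qquad\|\Xi_t^A-\Xi_t^{A'}\|\le C\|A-A'\|_\infty,
\]
\[
\|\gamma_g(\xi)-\gamma_{g'}(\xi)\|_\infty\le(1+C\varepsilon)\|g-g'\|_\infty .
\]
Since $\D$ is $C^1$ and $K$ is compact, the derivative of $\D$ at all the points involved is within $o(1)$ of its value at $(\xi_u,0)$. Lemma~\ref{defect lemma} now yields $\|\D(\xi,\gamma_g(\xi))\|\le(\varepsilon/20+o(1))\delta$, and then
\begin{align*}
\|\mathcal S(g,A)\|_\infty&\le\tfrac4{20}\varepsilon+\tfrac2{20}\varepsilon+o(1)\le\varepsilon,\\
\|\mathcal Tg-\mathcal Tg'\|_\infty&\le\big(\tfrac2{20}+o(1)\big)\|g-g'\|_\infty\le\tfrac12\|g-g'\|_\infty,\\
\|\mathcal S(g,A)-\mathcal S(g,A')\|_\infty&\le\big(\tfrac3{20}+o(1)\big)\|A-A'\|_\infty\le\tfrac12\|A-A'\|_\infty .
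\end{align*}
For $g\in\mathfrak B$ the flows $\Theta^g$ and $\Theta^0$ agree on $K$, so $\gamma_g$ and its derivative vanish there. By Lemma~\ref{defect lemma}, the same holds for $\mathcal Tg$. Thus $\mathcal T$ maps $\mathfrak B$ into itself, and the iterates $g_n:=\mathcal T^n0$ converge uniformly to a fixed point $g\in\overline{\mathfrak B}$.

We finish with the fiber contraction argument of Hirsch and Pugh \cite{HP}. Let $A\in\mathfrak A$ be the fixed point of $\mathcal S(g,\cdot)$. Then
\[
\|Dg_{n+1}-A\|_\infty\le\tfrac12\|Dg_n-A\|_\infty+\|\mathcal S(g_n,A)-\mathcal S(g,A)\|_\infty .
\]
The last term tends to zero, because $A$ is uniformly continuous and $\D$ is $C^1$. Hence $Dg_n\to A$ uniformly, and $g\in\mathfrak B$.
\end{proof}

\subsection{Proof of main results}\label{sec proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $g$ from Lemma~\ref{fixed point lemma}, write $\Theta=\Theta^g$, and set $\Psi(\xi):=\U(\xi,\gamma_g(\xi))$. This is a $C^1$ map into $\XX_0\subset C^{2+\alpha}(\overline{\Omega_0})$. Let $V$ be a neighborhood of $K$ such that $\Theta_tV\subset K_{\delta/2}$ for $|t|\le\ell+4$. For $\xi\in V$, define
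\[
u^\xi:=\int T_{-t}\big[\kappa\Psi_0(\Theta_t\xi)+H(\Theta_t\xi)g(\Theta_t\xi)\big]\,dt,\qquad g^\xi:=\int T_{-t}g(\Theta_t\xi)\,dt,
\]
both integrals being over $|t|\le\ell+4$. By the flow property and the supports of the integrands,
\begin{equation}\label{equivariance}
\Psi(\Theta_t\xi)=T_tu^\xi\quad\text{on }\Omega_0,\qquad\text{for }|t|\le2 .
\end{equation}
For these $t$, equation \eqref{fixed point} at the point $\Theta_t\xi$ reads
\[
T_{-t}g(\Theta_t\xi)=\kappa(\cdot-t)\big(g^\xi-\F(u^\xi)\big).
\]
Integrating over $|t|\le2$ gives $g^\xi=g^\xi-\F(u^\xi)$ on $\Omega_0$. Therefore
\begin{equation}\label{exact}
\F(\Psi(\xi))=0\qquad\text{for all }\xi\in V .
\end{equation}

Since $g$ and $Dg$ vanish on $K$, \eqref{on K} gives $\Psi(\xi_u)=u$ and $D\Psi(\xi_u)=D\Psi_0(\xi_u)$. By \eqref{lipschitz} and Lemma~\ref{jets}, the map $P\Psi$ is injective on the compact set $K$ and is an immersion at each of its points. After shrinking $V$, it is an embedding. Let $V'\Subset V$ be a smaller neighborhood of $K$ and put $\M:=P\Psi(V')$. We use the embedding to regard $\Psi$ and $\Theta$ as defined on $P\Psi(V)$, so that $P\Psi=\operatorname{id}$.

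Let $f\in C^1(\R^N)$ agree on $\M$ with
\begin{equation}\label{formula for f}
\bv\longmapsto\frac{d^N}{dx^N}\Big|_{x=0}\V\Psi(\bv).
\end{equation}
Applying $P$ to \eqref{equivariance} and differentiating in $t$, we see that the orbits of $\Theta$ in $\M$ are solutions of \eqref{ode}, written as a first-order system. By uniqueness for \eqref{ode}, $\M$ is locally invariant. Part (a) follows from $\Psi(\xi_u)=u$ and $\Theta_t\xi_u=\xi_{T_tu}$.

In part (b), uniqueness gives $\bv(x+t)=\Theta_t\bv(x)$. By \eqref{equivariance}, $u(x+t,y)=\Psi(\bv(x))(t,y)$ whenever $|t|<1$ and $x,x+t\in I$. Thus $u$ solves \eqref{pde} by \eqref{exact}, and $\V u=v$ because $P\Psi=\operatorname{id}$. The last claim holds since $\Psi$ is bounded on $\M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{linearization}]
The tangent space to $\M$ at $\bv(x)$ is $PT_xE_u$, and $D\Psi(\bv(x))PT_xe=T_xe$ for $e\in E_u$. Differentiating \eqref{formula for f} shows that $\V e$ solves the linearized ODE. By uniqueness, every solution tangent to $\M$ arises in this way. Lemma~\ref{jets} shows that $\|e\|_x$ and $|PT_xe|$ are uniformly comparable, so one is bounded exactly when the other is. Finally, $E_u$ contains all bounded solutions of the linearized PDE.
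\end{proof}

\begin{proof}[Proof of Corollary~\ref{dimension}]
Differences of elements of $\A$ lie in the spaces $E_L$. The union of the unit spheres of these spaces is compact, so the $C^2(\overline{\Omega_0})$ norm is uniformly equivalent to $\|\cdot\|_0$ on them. By \eqref{lipschitz}, $P$ is then a bi-Lipschitz map of $\A$ into $\R^N$, and $T_1$ is Lipschitz on $\A$. A Lipschitz map of a compact set of finite box dimension has finite entropy. The lower bound is \eqref{lipschitz} applied to $T_xu$ and $T_xu'$.
\end{proof}

\subsection{Extensions}\label{sec ext}

\subsubsection*{Parameters}
Suppose that $\mathcal F$ and the oblique conditions depend smoothly on $\lambda\in\R^m$. We include $\lambda$ among the variables in $\mathcal O$ and $\mathcal K$, keeping the slices $\mathcal O_y$ convex. Then Theorem~\ref{main} holds with $\M\subset\R^N\times\R^m$ and with $f$ and $\Psi$ of class $C^1$ in $(\bv,\lambda)$.

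To see this, treat $\lambda=\lambda(x)$ as a further unknown, add the equation $\lambda'=0$, and append $\lambda(0)$ to $Pu$. The linear problems become triangular,
\[
(w,\dot\lambda)\longmapsto(Lw+\mathbf q\cdot\dot\lambda,\ \dot\lambda'),
\]
with $\mathbf q$ bounded in every $C^j_\bdd$. Since $\pm\phi_\pm'\ge1$, the operator $d/dx+\phi_\pm'\colon H^k(\R)\to H^{k-1}(\R)$ is invertible. So Proposition~\ref{invertible} holds with the same weights. In Lemma~\ref{jets}, the limiting solution has $\dot\lambda=0$. The other steps are unchanged.

\subsubsection*{Internal interfaces}
Now divide the strip into two layers along a line $\Gamma_*=\R\times\{y_*\}$, and impose an equation as in \eqref{pde} in each. We require $u$ to be continuous and to satisfy
\begin{equation}\label{transmission}
\mathcal G_*(u,u_x,u_y^+,u_y^-)=0\quad\text{on }\Gamma_*,\qquad\frac{\partial\mathcal G_*}{\partial u_y^+}>0>\frac{\partial\mathcal G_*}{\partial u_y^-}.
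\end{equation}
Here $\pm$ denote limits from above and below, and $\mathcal G_*$ is smooth on a convex open set. Define $\A$ by imposing \eqref{bound} on each closed layer and confining the arguments of $\mathcal G_*$ to a compact subset of that set. After folding one layer onto the other, the interface conditions satisfy the complementing condition of \cite{ADN}. Schauder estimates of all orders therefore hold in each layer.

\begin{theorem}[Reduction with an interface]\label{layers}
There are $N$ and a Lipschitz function $f\colon\R^N\to\R$ such that $\V u$ solves \eqref{ode} for every $u\in\A$. Moreover,
\[
\|u-u'\|_{W^{1,\infty}(\Omega_x)}\le Ce^{C|x|}|Pu-Pu'|\qquad\text{for all }u,u'\in\A .
\]
\end{theorem}

This is the type of reduction studied by Romanov \cite{Romanov} for parabolic equations. In the proof, the coordinates and gauge depend on the solution of the linear problem, as in the Bers--Nirenberg representation; see \cite{AIM}.

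\begin{proof}
The difference $w=u-u'$ solves a linear transmission problem whose coefficients are uniformly smooth in each layer. We claim that
\begin{equation}\label{layer growth}
|w(x,y)|\le Ce^{C|x|}\|w\|_{W^{1,\infty}(\Omega_0)} .
\end{equation}
Granting this, we argue as in Lemma~\ref{jets}. If $\|w\|_{W^{1,\infty}(\Omega_0)}\le C|Pw|$ failed for every $N$, then \eqref{layer growth} and Schauder estimates would give a nonzero solution of a limiting linear problem whose trace vanishes to infinite order at $0$. By unique continuation it vanishes in the upper layer. Its Cauchy data on $\Gamma_*$ from below then vanish, so it is zero in the lower layer too, a contradiction. The stated estimate follows. By Schauder estimates, $(\V u)^{(N)}(0)$ is then a Lipschitz function of $Pu$ on $P\A$, and we let $f$ be a Lipschitz extension of it.

To prove \eqref{layer growth}, put
\[
W:=e^{i\omega(y)}\big(w_x-i(q_1w_y+q_2w_x+q_3w)\big).
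\]
Here $\omega$ is linear, equal to $0$ on oblique walls and $\pi/2$ on Dirichlet walls. The $q_i$ are real and uniformly smooth in each layer, with $q_1\ge c$. We choose them so that $q_1w_y+q_2w_x+q_3w$ is the boundary operator on each oblique wall, and so that its jump across $\Gamma_*$ is the transmission operator. The signs in \eqref{transmission} make this possible. Then $W$ is Lipschitz on $\overline\Omega$ and real on $\partial\Omega$.

In two dimensions, ellipticity gives $|D^2w|^2\le-C\det D^2w+C(|\nabla w|+|w|)^2$; see \cite[Section 12.2]{GT}. With $z=x+iy$, it follows that $|W_{\bar z}|\le k_0|W_z|+C(|W|+|w|)$ for a constant $k_0<1$. Hence
\[
|W_{\bar z}-\nu W_z|\le C(|W|+|w|)
\]
for a measurable $\nu$ with $|\nu|\le k_0$. Let $Z=X+iY$ be the quasiconformal self-map of $\Omega$ with Beltrami coefficient $\nu$ that fixes the ends and the origin. By reflection it extends to the plane, commuting with translation by $2i$. It is therefore quasisymmetric, $Z$ and $Z^{-1}$ are H\"older continuous with some exponent $\beta>0$ on unit disks, and $DZ^{-1}$ is bounded in $L^p$ on unit disks for some $p>2$. All constants depend only on $k_0$; see \cite{AIM}.

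Let $U:=\theta W$, $\tilde w:=\theta w$, and $E:=\mathbf 1_{\Omega_0}\|w\|_{W^{1,\infty}(\Omega_0)}$. In the variable $Z$ we have $|\db U|\le m(|U|+|\tilde w|+E)$, where $m=C|DZ^{-1}|$. So there is $b$ with $|b|\le m$ and
\[
|\db U+bU|\le m(|\tilde w|+E).
\]
Extend $U$ and $b$ by Schwarz reflection to the cylinder $\mathbb C/2i\mathbb Z$, on which $\mathcal E(Z)=(1-e^{-\pi Z})^{-1}$ is a fundamental solution of $\db$. The function
\[
s(Z):=\int\big(\mathcal E(Z-Z')-\mathcal E(-Z')\big)b(Z')\,dX'\,dY'
\]
solves $\db s=b$ and is real on the walls. Since $p>2$, its oscillation on unit disks is uniformly bounded.

Let $\tau=(n+\frac12)\pi$ be large and $\phi:=\tau X-\re s$. The function $e^sU$ vanishes for $X\ll0$ and is $O(e^{CX})$. It equals the convolution of $\db(e^sU)$ with $e^{n\pi Z}\mathcal E(Z)$, since the difference is holomorphic on the cylinder and $O(e^{\tau X})$. The weighted kernel
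\[
e^{-\tau X}|e^{n\pi Z}\mathcal E(Z)|=|2\sinh(\pi Z/2)|^{-1}
\]
does not depend on $n$. H\"older's inequality thus gives
\begin{equation}\label{sup one}
\sup e^{-\phi}|U|\le C\sup e^{-\phi}(|\tilde w|+E),
\end{equation}
with $C$ independent of $\tau$.

Next, given a point $Z_0$ of the strip, let $z_l$ be the preimage of $Z_0-l/\tau$ for $l=0,1,\dots$. The segment $[z_l,z_{l+1}]$ has length at most $C\tau^{-\beta}$. By quasisymmetry its image lies within $C/\tau$ of $Z_0-l/\tau$, so $\phi\le\phi(Z_0)-l/2+C$ on it. Integrating $\nabla\tilde w$ along these segments and summing over $l$,
\begin{equation}\label{sup two}
\sup e^{-\phi}|\tilde w|\le C\tau^{-\beta}\sup e^{-\phi}(|U|+|\tilde w|+E).
\end{equation}
All these suprema are finite. For a fixed large $\tau$, \eqref{sup one} and \eqref{sup two} give $\sup e^{-\phi}|\tilde w|\le C\sup e^{-\phi}E$. As $|\phi|\le C(1+|x|)$, this proves \eqref{layer growth} for $x\ge1$. The case $x\le-1$ follows by reflection.
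\end{proof}

\section{Failure of the reduction in higher dimensions}\label{sec failure}

With two transversal directions, a solution can pass from one Fourier mode to another of twice the frequency, again and again. This mechanism goes back to the counterexamples of Pli\'s and Miller to unique continuation. Krymskii, Logunov, and Pagano \cite{KLP} used it to obtain doubly exponential decay for linear equations with $x$-dependent $C^1$ coefficients. We need a smooth equation with no dependence on $x$. As in the parabolic examples of Eden, Kalantarov, and Zelik \cite{EKZ}, one solution will serve as a clock that drives the coefficients.

\begin{proof}[Proof of Theorem~\ref{failure}]
Take $\Omega'=\mathbb T^{n-2}\times(0,\pi)$, realized as a tubular neighborhood of a torus in $\R^{n-1}$. Let $y_1$ be one of the angles and $y_2\in(0,\pi)$ the normal coordinate. Nothing will depend on the other angles, and we omit their Laplacian from the notation. The equation is
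\begin{equation}\label{example}
u_{xx}+a_1(u)u_{y_1y_1}+a_2(u)u_{y_2y_2}+u+b_0(u,u_x)+b_1(y,u,\nabla u)=0,
\end{equation}
with $u_{y_2}=0$ on the boundary. The smooth functions $a_1,a_2$ take values in $[1,16]$, and $(a_1,a_2)$ equals $(16,1)$ for $u\ge\frac14$ and $(1,16)$ for $u\le-\frac14$.

\emph{Step 1: the clock.} Use polar coordinates $(u,u_x)=(r\sin\vartheta,r\cos\vartheta)$, and let
\[
b_0:=-h(u)(r^2-1)(2-r^2)u_x,
\]
where $h\ge0$ is smooth, small, supported in $[-\frac14,\frac14]$, and positive at $0$. Let $u_0=U(x)$ be a solution of $U''+U+b_0(U,U')=0$ with $1<r^2<2$. Along it,
\[
\tfrac12\le\vartheta'\le2,\qquad(r^2)'=2h(U)(r^2-1)(2-r^2)U'^2 .
\]
The orbit is thus a spiral $r=r_0(\vartheta)$, $\vartheta\in\R$, running from $r=1$ to $r=\sqrt2$. Since $(r^2-1)(2-r^2)$ has bounded logarithmic derivative,
\begin{equation}\label{turns}
r_0(\vartheta+2\pi)-r_0(\vartheta)\ge ce^{-C|\vartheta|}.
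\end{equation}
Let $x_m$ be the zero of $U$ where $\vartheta=m\pi$, and $c_m$ the critical point in $(x_m,x_{m+1})$. Let $I_m$ be the component of $\{|U|\le\frac12\}$ containing $x_m$. Then $|U'|\ge\frac12$ on $I_m$, and $c_m$ is at distance at least $\pi/3$ from $I_m$ and $I_{m+1}$.

\emph{Step 2: the cascade.} Let $k$ be a large integer. For $m\ge1$ put $k_m:=2^mk$, and let $j=j(m)$ be $1$ for even $m$ and $2$ for odd $m$. The linearization of \eqref{example} at $U$, with $b_1$ omitted, has a solution $A_m(x)\cos(k_my_j)$ on $[x_{m-1},x_{m+1}]$ with $A_m>0$ and
\begin{equation}\label{riccati}
-A_m'/A_m=k_m\sqrt{a_j(U)}+O(1).
\end{equation}
Indeed, $q=-A_m'/A_m$ must satisfy $q'=q^2-k_m^2a_j(U)+O(1+|q|)$. For a large fixed $C$ and large $k$, the region $|q-k_m\sqrt{a_j(U)}|\le C$ is invariant as $x$ decreases. Normalize by $A_1(c_0)=1$ and $A_{m+1}(c_m)=A_m(c_m)$. Then $A_m\le e^{-ck_m}$ on $I_m$, and $|A_m^{(l)}|\le C_lk_m^lA_m$.

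On the part of $(x_m,x_{m+1})$ where $|U|\ge\frac14$, \eqref{riccati} gives
\begin{equation}\label{crossing}
\big(\log(A_{m+1}/A_m)\big)'=4k_m-2k_m+O(1)\ge k_m .
\end{equation}
For $x\ge\inf I_1$, let $w$ be the sum of these modes with cutoffs. Mode $m$ is switched on near the right end of $I_{m-1}$ (if $m\ge2$) and off near the left end of $I_{m+1}$, in both cases where $\frac14\le|U|\le\frac12$. By \eqref{crossing}, the other modes present on $I_m$ have amplitude at most $e^{-ck_m}A_m$.

Define $w$ for $x\le\sup I_0$ by the same construction with $x$ reversed, using $k_m:=k_{1-m}$ and $j(m):=j(1-m)$ for $m\le0$. At the facing ends of $I_0$ and $I_1$, the function $w$ is a positive multiple of $\cos(k_1y_2)$, with amplitude increasing on the left and decreasing on the right. On the central interval between them, we join these smoothly by $w=A(x)\cos(k_1y_2)$, with $A>0$ and $A'U'\ge0$. Then $w$ satisfies the Neumann condition, and $|\partial^\beta w|\le C_\beta\exp(-ce^{c|x|})$. Set $u_1:=U+\varepsilon w$, with $\varepsilon>0$ small depending on $k$.

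\emph{Step 3: the residual.} Let $e$ be the left-hand side of \eqref{example} at $u_1$, with $b_1$ omitted. Where $|U|\ge\frac12$ this equation is linear near $U$, so $e$ vanishes outside the $I_m$ and the central interval. On $I_m$ it consists of cutoff errors and quadratic terms. Hence
\begin{equation}\label{residual}
|\partial^\beta e|\le C_\beta\,\varepsilon k_m^{|\beta|+2}e^{-ck_m}A_m\qquad\text{on }I_m\times\Omega'.
\end{equation}
Let $(r,\vartheta)$ now be the polar coordinates of $(u_1,\partial_xu_1)$, with $\vartheta$ close to its value for $U$. Consider the displacement from the spiral,
\[
\mathbf n:=\big(r-r_0(\vartheta),\ \partial_{y_1}u_1,\ \partial_{y_2}u_1\big).
\]
Up to quadratic terms, its first component is $\varepsilon(U'w_x-U''w)$ times a factor bounded above and away from zero. On $I_m$ we have $|U'A_m'-U''A_m|\ge ck_mA_m$ by \eqref{riccati}. The first component of $\mathbf n$ carries $\cos(k_my_j)$ and another carries $\sin(k_my_j)$, so
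\[
|\mathbf n|\ge c\varepsilon k_mA_m,\qquad|\partial^\beta\mathbf n|\le C_\beta\,\varepsilon k_m^{|\beta|+1}A_m\qquad\text{on }I_m\times\Omega'.
\]
On the central interval, $U'A'-U''A\ge A/2$, so $\mathbf n\ne0$ there too. Define $\mathbf b:=-e\,\mathbf n/|\mathbf n|^2$ on these sets and $\mathbf b:=0$ elsewhere. It is smooth, and by \eqref{residual} all of its derivatives are $O(\exp(-ce^{c|x|}))$.

\emph{Step 4: the nonlinearity.} For small $\varepsilon$, the map $(x,y)\mapsto(\vartheta,y)$ is a diffeomorphism, and its derivatives and those of its inverse are bounded. We may thus regard $\mathbf b$ as a function of $(\vartheta,y)$. By \eqref{turns}, there is a width $\delta(\vartheta)=c\exp(-C\sqrt{1+\vartheta^2})$ for which the tube $|r-r_0(\vartheta)|\le\delta(\vartheta)$ lies in the annulus and does not overlap itself. In this tube put
\[
b_1(y,u,\nabla u):=\zeta\Big(\frac{r-r_0(\vartheta)}{\delta(\vartheta)}\Big)\,\mathbf b(\vartheta,y)\cdot\big(r-r_0(\vartheta),\,u_{y_1},\,u_{y_2}\big),
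\]
where $\zeta\in C_c^\infty(-1,1)$ equals $1$ on $[-\frac12,\frac12]$. Put $b_1:=0$ elsewhere. The decay of $\mathbf b$ beats every power of $1/\delta$, so $b_1$ is $C^\infty$ across the two limit circles. It vanishes along $u_0$. For small $\varepsilon$, the function $u_1$ stays where $\zeta=1$, so $b_1=\mathbf b\cdot\mathbf n=-e$ along $u_1$. Both functions therefore solve \eqref{example}.
\end{proof}

The principal coefficients in \eqref{example} do not involve $\nabla u$, so the equation can also be written in the divergence form used in \cite{CWW}.

\section{Water waves of arbitrary amplitude}\label{sec ww}

\subsection{Statement of the problem}
Consider a steady gravity wave occupying the region $0<z<\eta(x)$. Its stream function $\psi$ satisfies
\begin{equation}\label{ww}
\left\{\begin{aligned}
\Delta\psi+\gamma(\psi,z)&=0&&\text{for }0<z<\eta(x),\\
\psi&=m&&\text{on }z=0,\\
\psi=0,\quad|\nabla\psi|^2+2g\eta&=Q&&\text{on }z=\eta(x).
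\end{aligned}\right.
\end{equation}
The constant $g$ and the smooth function $\gamma$ are fixed, while the flux $m$ and the Bernoulli constant $Q$ are parameters. Waves with vorticity correspond to $\gamma=\gamma(\psi)$. Dependence on $z$ allows for continuous stratification, in which case $\psi$ is the pseudo stream function.

For $\delta>0$, let $\mathscr W_\delta$ be the set of all solutions $(\psi,\eta,m,Q)$ such that
\begin{equation}\label{ww class}
\|\psi\|_{C^{2+\alpha}_\bdd}+\|\eta\|_{C^{2+\alpha}_\bdd}\le1/\delta,\qquad\eta\ge\delta,\qquad\psi\ge\delta(\eta-z).
\end{equation}
The last condition holds whenever $\psi_z\le-\delta$. It rules out stagnation on the surface, but it permits stagnation points and critical layers in the bulk.

\subsection{Main results}

\begin{theorem}[An ODE for the wave profile]\label{ww theorem}
For every $\delta>0$ there are $N$ and a $C^1$ function $f$ such that every wave in $\mathscr W_\delta$ satisfies
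\begin{equation}\label{ww ode}
\eta^{(N)}=f(\eta,\eta',\dots,\eta^{(N-1)},m,Q).
\end{equation}
Within $\mathscr W_\delta$, the whole flow is determined by $m$, $Q$, and the values of $\eta,\dots,\eta^{(N-1)}$ at one point. These data lie on a locally invariant $C^1$ manifold, and every orbit of \eqref{ww ode} in that manifold is the profile of an exact solution of \eqref{ww} on the corresponding interval.
\end{theorem}

Next consider two layers in the channel $0<z<1$, separated by the interface $z=\eta(x)$, with density $1$ below and $\rho>0$ above. The stream functions $\psi_1$ (lower) and $\psi_2$ (upper) solve $\Delta\psi_i+\gamma_i(\psi_i)=0$ with $\gamma_i$ smooth, and they take prescribed constant values on the walls. On the interface,
\begin{equation}\label{two layer}
\psi_1=\psi_2=0,\qquad|\nabla\psi_1|^2-\rho|\nabla\psi_2|^2+2g(1-\rho)\eta=Q .
\end{equation}

\begin{theorem}[Internal waves and bores]\label{bore theorem}
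Fix the data of the two-layer problem and $\delta>0$. Consider the solutions whose $C^{2+\alpha}_\bdd$ norms are at most $1/\delta$ and which satisfy $\delta\le\eta\le1-\delta$ and $|\psi_i|\ge\delta|z-\eta|$. For all of them, the horizontal velocity along the lid solves one ODE of the form \eqref{ode} with $f$ Lipschitz. Within this class, the initial data for the ODE determine the flow.
\end{theorem}

This class includes flows with critical layers, such as the small homogeneous-density bores with a half cat's eye found in \cite{CWW}.

\subsection{Reformulating the problem}
We need a pointwise change of variables that fixes the free boundary. The usual partial hodograph transformation breaks down at a critical layer, so we modify it. For a large constant $\Lambda$, set
\begin{equation}\label{hodograph}
\varphi:=1-e^{-\Lambda\psi},\qquad u:=z+\varphi,\qquad y:=\frac z{z+\varphi}.
\end{equation}

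\begin{proof}[Proof of Theorem~\ref{ww theorem}]
By \eqref{ww class}, $z+\varphi$ is bounded away from zero, and
\[
(z+\varphi)^2\,\partial_zy=1-e^{-\Lambda\psi}-\Lambda ze^{-\Lambda\psi}\psi_z .
\]
There is $\delta'>0$, depending only on $\delta$, such that $\psi\le\delta'$ implies $z\ge\delta/2$ and $\psi_z\le-\delta/2$. The right-hand side has a positive lower bound on this set. Where $\psi\ge\delta'$, it is at least $1-(1+C\Lambda)e^{-\Lambda\delta'}$, which exceeds $\frac12$ for $\Lambda$ large. So $(x,z)\mapsto(x,y)$ maps the fluid domain diffeomorphically onto $\Omega$, with uniform bounds.

Regard $u$ as a function of $(x,y)$. Then $z=yu$, $\varphi=(1-y)u$, and $u(x,1)=\eta(x)$. The function $u$ is bounded in $C^{2+\alpha}_\bdd$, and $(y,u,\nabla u,D^2u)$ stays in a compact subset of
\[
\mathcal O:=\{u>0,\ (1-y)u<1,\ u+yu_y>0\},
\]
whose slices are convex. Conversely, any $u$ with values in $\mathcal O$ defines $\eta$ and $\psi$ through \eqref{hodograph}.

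Write the Laplacian in the new coordinates as $a^{il}\partial_i\partial_l+(\Delta y)\partial_y$. The matrix $(a^{il})$ is a positive definite function of $(y,u,\nabla u)$. Using $\Delta(yu)=\Delta z=0$ to eliminate $\Delta y$, we find
\[
\Delta\varphi=\Delta u=\frac u{u+yu_y}\,a^{il}\partial_i\partial_lu+(\text{a smooth function of }y,u,\nabla u).
\]
The interior equation is therefore quasilinear and elliptic on $\mathcal O$. Bernoulli's condition becomes
\begin{equation}\label{bernoulli}
Q-2gu-\frac{(1+u_x^2)u^2}{\Lambda^2(u+u_y)^2}=0\qquad\text{on }\Gamma_1,
\end{equation}
which is oblique. On $\Gamma_0$ we have $u=\lambda_1:=1-e^{-\Lambda m}$. Subtracting $(1-y)\lambda_1$ from $u$ makes this condition homogeneous, and it preserves both the convexity and the trace on $\Gamma_1$. The result now follows from Theorem~\ref{main} with the parameters $(\lambda_1,Q)$, as in Section~\ref{sec ext}.
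\end{proof}

\begin{proof}[Proof of Theorem~\ref{bore theorem}]
In the lower layer, apply \eqref{hodograph} to $|\psi_1|$. In the upper layer, apply it with $(z,\psi,u,y)$ replaced by $(1-z,|\psi_2|,1-u,2-y)$. This gives a continuous function $u$ on $\R\times(0,2)$ that equals $\eta$ on $y=1$, is constant on each wall, and solves a quasilinear elliptic equation in each layer. As in \eqref{bernoulli}, the condition \eqref{two layer} becomes
\[
\frac{1+u_x^2}{\Lambda^2}\left(\frac{u^2}{(u+u_y^-)^2}-\frac{\rho(1-u)^2}{(1-u+u_y^+)^2}\right)+2g(1-\rho)u-Q=0 .
\]
This has the signs required in \eqref{transmission}. After subtracting a linear function of $y$ and rescaling the strip, Theorem~\ref{layers} applies. On the lid, $\partial_z\psi_2$ is a fixed nonconstant affine function of $u_y$, which completes the proof.
\end{proof}

\end{document}
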